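\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fD}{\mathfrak D}
\newcommand{\N}{\mathrm N}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\OO}{\mathcal O}
\newcommand{\pl}{\preccurlyeq}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title[The fourth moment in dimension three]{The fourth moment of Hecke--Maass forms on arithmetic hyperbolic three-orbifolds}
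\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the fourth moment of Hecke--Maass forms on a compact arithmetic hyperbolic three-orbifold of maximal level has the Gaussian mean value $3$. The formula is unconditional, allows any smooth test function and saves a power of the eigenvalue. The moment is related to a sum over pairs of quaternions of equal norm, in which three families of pairs give the three terms of Wick's formula.
\end{abstract}
\maketitle

\section{Introduction}
The \emph{random wave conjecture} of Berry \cite{Be} predicts that eigenfunctions of large eigenvalue on a negatively curved manifold have Gaussian values. We study its fourth moment in dimension three.

Let $F$ be a number field with one complex place and $r\geq0$ real places. Let $B$ be a quaternion division algebra over $F$ ramified at every real place, $\OO$ a maximal order, and $G=PB^\times$. Let $K\subset G(\mathbb A_F)$ be the product of a maximal compact subgroup at infinity and the normalizers of the orders $\OO_\fp$. Then
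$$X=G(F)\backslash G(\mathbb A_F)/K$$
is a finite union of compact hyperbolic orbifolds $\Gamma\backslash\HH$. Every closed arithmetic hyperbolic three-manifold is commensurable with a component of such an $X$. Write $V$ for the volume of $X$ and $\mu$ for the normalized volume measure. The space $L^2(X,\mu)$ has an orthonormal basis of real Hecke--Maass forms $\phi_j$, unique up to signs, with Laplace eigenvalues $1+t_j^2$. By Weyl's law
$$\mathcal N(T):=\#\{j:0<t_j\leq T\}\sim\frac{VT^3}{6\pi^2}.$$
Berry's model gives the following prediction. For its counterpart on surfaces see \cite[Conjecture 1.3]{BKY} and \cite[Conjecture 1.1]{Hu}.

\begin{conj}\label{conj}
If $\psi\in C^\infty(X)$, then $\int_X\psi\phi_j^4\,d\mu\to3\int_X\psi\,d\mu$ as $t_j\to\infty$.
\end{conj}

On the modular surface, Buttcane and Khan \cite{BK} proved the case $\psi=1$ under the Lindel\"of hypothesis, and a recent preprint of Zhu \cite{Zh} gives an unconditional proof. For holomorphic forms, Khan \cite{Kh} obtained the conjectured fourth moment on average.

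In dimension three the exponent $4$ is the critical one in the estimates of Sogge \cite{So}, which give $\|\phi_j\|_4^4\ll t_j$. Negative curvature saves a power of a logarithm \cite{BS}. Power savings for Hecke--Maass forms are known for $2<p<4$ by work of Hou \cite{Ho} and Gao--Wu--Xi \cite{GWX}, and for $p=\infty$; see \cite{BHM,Ma}. The model itself also needs testing here. Rudnick and Sarnak \cite{RS} found arithmetic three-manifolds on which eigenfunctions reach the size $t_j^{1/2}$, far above the Gaussian prediction (see also \cite{Mi}). We know of no earlier unconditional asymptotic formula for the fourth moment on these spaces.

We show that Conjecture \ref{conj} is true on average.

\begin{thm}\label{main}
There is $\delta=\delta(F)>0$ such that for every $\psi\in C^\infty(X)$
$$\sum_{0<t_j\leq T}\int_X\psi\,\phi_j^4\,d\mu=3\cdot\frac{VT^3}{6\pi^2}\int_X\psi\,d\mu+O_{X,\psi}(T^{3-\delta}).$$
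\end{thm}

The average carries no arithmetic weights. By subtraction, the asymptotic also holds on the intervals $[T,T+T^{1-\delta/2}]$. Approximating an indicator function from both sides gives

\begin{cor}
If $\mathcal A\subset X$ has positive measure and boundary of measure zero, then
$$\lim_{T\to\infty}\frac1{\mathcal N(T)}\sum_{0<t_j\leq T}\frac1{\mu(\mathcal A)}\int_{\mathcal A}\phi_j^4\,d\mu=3.$$
\end{cor}

The inequalities of Markov and H\"older give

\begin{cor}[Bounded norms]
Let $L\geq1$. Outside a set of indices of upper density at most $3L^{-4}$, we have $L^{-2}\leq\|\phi_j\|_p\leq L$ for all $1\leq p\leq4$.
\end{cor}

We do not prove Conjecture \ref{conj} for individual forms.

\section{Comparing surfaces with three-orbifolds}
In the plane, four unit vectors with sum zero form two opposite pairs. This fact lies behind the constant $3$ in \cite{Zh}. In space, such quadruples form a family of dimension five, and the paired ones have dimension four. So local geometry no longer singles out the terms of Wick's formula.

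There is also an arithmetic difference. Nelson \cite{Ne} used theta functions to study quartic averages of eigenforms. Khayutin, Nelson and Steiner \cite{KS,KNS,St} bounded fourth moments at a point of a surface by counting pairs of quaternions of equal norm. On a surface, one expects as many relevant pairs as there are diagonal ones. On $X$ one expects $T^5$ pairs, of which $T^4$ are diagonal.

This loss cannot always be repaired at a fixed point. In the examples of \cite{RS} there are points where $O(T^2)$ forms carry a positive proportion of $\sum_{t_j\leq T}\phi_j(z)^2\asymp T^3$, so that $\sum_{t_j\leq T}\phi_j(z)^4\gg T^4$. We must therefore make use of the integral over $z$.

\section{High Level Sketch}
The functional equation of the Rankin--Selberg $L$-function detects the condition $j=k$ by a sum of $\lambda_j(\fn)\lambda_k(\fn)$ over $\N\fn\leq T^2$. We insert this into $\sum_{j,k}\phi_j(z)^2\phi_k(z)^2$ and apply the pre-trace formula twice. This is a form of the theta identities just cited. It produces pairs $\gamma,\gamma'\in\OO$ of size $T^{1/2}$ and essentially equal norm, which move $z$ by the same distance up to $O(1/T)$.

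The pairs $\gamma'=\gamma$ and $\gamma'=\bar\gamma$ each give one third of the main term, through a pole at $s=1$. The scalar pairs give the last third, through a pole at $s=0$. The two residues agree by Borel's volume formula.

For the other pairs, the integral over $z$ is negligible unless the two displacement functions have nearly the same gradient. These three conditions, each of precision $T^{-1/2}$, should reduce $T^5$ to $T^{7/2}$. To prove a saving we group the pairs into conjugacy classes. The sum over $\tr(\gamma\gamma')$ can then be compared with an integral, unless $\gamma$ and $\gamma'$ nearly commute. Such pairs are counted separately.

\section{Proof of Theorem \ref{main}}
\subsection{Setup}
Let $\fo$ be the ring of integers of $F$, $d_F$ its absolute discriminant, and $\fD$ the product of the primes ramified in $B$. The ideals $\fa,\fl,\fn$ are integral and prime to $\fD$. We write $\zeta$ for $\zeta_F$ without its Euler factors $\zeta_\fp$ at $\fp\mid\fD$, and omit these primes from the other $L$-functions as well. We view $F\subset\C$ and $B\subset M_2(\C)$. Borel's formula \cite{Bo}, summed over the components of $X$, reads
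\begin{equation}\label{vol}
V=\frac{d_F^{3/2}\zeta_F(2)}{2(4\pi^2)^{r+1}}\prod_{\fp\mid\fD}\frac{\N\fp-1}{2}.
\end{equation}

Let $\mathcal H(\fn)$ consist of the finite adelic points of $G$ that are represented, at each $\fp\nmid\fD$, by an element of $\OO_\fp$ whose norm generates $\fn\fo_\fp$. The Hecke operator $T_\fn$ has kernel $c_\fn=\N\fn^{-1/2}1_{\mathcal H(\fn)}$ and eigenvalues $\lambda_j(\fn)$. The kernel of $T_\fl T_\fn$ is $c_{\fl,\fn}=\sum_{\mathfrak d\mid(\fl,\fn)}c_{\fl\fn/\mathfrak d^2}$.

Finitely many $\phi_j$ are locally constant, namely those of the form $\pm\chi\circ\nr$ with $\chi^2=1$. Every other $\phi_j$ corresponds \cite{JL} to a cuspidal representation $\pi_j$ of $\mathrm{PGL}_2(\mathbb A_F)$, and the $\pi_j$ are distinct. They are discrete series of weight $2$ at the real places, Steinberg at $\fp\mid\fD$, and unramified elsewhere. For these forms put $L_j=L(1,\ad\pi_j)$. We shall use
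\begin{equation}\label{known}
\lambda_j(\fn)\ll_\varepsilon\N\fn^{7/64+\varepsilon},\qquad \|\phi_j\|_4^4\ll1+|t_j|,\qquad \sum_{|t_j|\leq Y}\phi_j(z)^2\ll Y^3\quad(Y\geq1).
\end{equation}
These are the bounds of \cite{BB} and \cite{So} and the local Weyl law. The last two are applied on a finite manifold cover.

Let $\E$ denote the value of a Hecke kernel at the identity. Equivalently, $\E$ is the integral against the product of the Plancherel measures. Thus $\E[\lambda(\fn)]$ is $\N\fn^{-1/2}$ if $\fn$ is a square and $0$ otherwise.

Fix a small $\eta>0$. We write $f\pl g$ if $f\ll T^{C\eta}g$ with $C$ depending only on $F$. Implied constants may depend on $X,\psi,\eta$. A quantity is \emph{negligible} if it is $O(T^{-A})$ for every $A$. Let $H\asymp T^{1-\eta}$, let $\fl$ be a square with $\N\fl\leq T^\eta$, and put
$$w(\tau)=e^{-(\tau-T)^2/H^2},\qquad P=\frac1{2\pi^2}\int_{\mathbb R} w(\tau)\tau^2d\tau,\qquad Z_\fl(s)=\sum_\fa\frac{\E[\lambda(\fl)\lambda(\fa^2)]}{\N\fa^s}.$$
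The coefficients of $Z_\fl$ are $\pl1/\N\fa$, so it converges absolutely for $\Re s>0$. Our main task is to prove

\begin{prop}\label{twisted}
We have
$$\sum_{t_j>0}w(t_j)L_j\lambda_j(\fl)\int_X\psi\phi_j^4\,d\mu-3VP\zeta(2)Z_\fl(1)\int_X\psi\,d\mu\pl T^{3-1/40}.$$
\end{prop}

We may suppose that $\psi$ is supported on one component. After changing $\OO$, this component is $\Gamma\backslash\HH$, where $\Gamma$ is the normalizer of $\OO$ in $G(F)$. Write $\psi$ as the sum of the $\Gamma$-translates of some $\psi_0\in C_c^\infty(\HH)$. Fix a closed ball $\Omega$ containing the support of $\psi_0$ in its interior.

\subsection{Reduction to a Sum over Pairs}
Put
\begin{gather*}
\mathcal L(s)=(d_F^2\N\fD)^s(2\pi)^{-(4+2r)s}\big(\Gamma(s)\Gamma(s+1)\big)^r\prod_{\fp\mid\fD}\zeta_\fp(s)\zeta_\fp(s+1),\\
\mathcal G(s)=\frac{(2s-1)\zeta(2s)\mathcal L(s)}{\mathcal L(1)\operatorname{Res}_{1}\zeta}.
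\end{gather*}

\begin{lem}\label{detect}
The function $\mathcal G$ is holomorphic for $\Re s>-1$, of polynomial growth in vertical strips, and satisfies $\mathcal G(1)=\zeta(2)$ and $\mathcal G(0)=\pi\zeta(2)/V$. If neither $\phi_j$ nor $\phi_k$ is locally constant, then
$$\frac1{2\pi i}\int_{(3)}\mathcal G(s)\prod_{\pm,\pm}\Gamma\Big(s\pm\frac{it_j}2\pm\frac{it_k}2\Big)\sum_\fn\frac{\lambda_j(\fn)\lambda_k(\fn)}{\N\fn^s}\,ds=1_{j=k}\,\Gamma(1+it_j)\Gamma(1-it_j)L_j.$$
\end{lem}
\begin{proof}
The functional equation gives $\zeta_F(2s)/\operatorname{Res}_1\zeta_F\sim-s^r\sqrt{d_F}/2\pi$ as $s\to0$. Also $\zeta_\fp(s)/\zeta_\fp(2s)\to2$. So $\mathcal G$ is regular at $0$ and
$$\mathcal G(0)=\frac{(2\pi)^{2r+3}}{d_F^{3/2}}\prod_{\fp\mid\fD}\frac2{(\N\fp-1)\zeta_\fp(2)}=\frac{\pi\zeta(2)}V$$
by \eqref{vol}. The other properties of $\mathcal G$ are clear.

The product of $\mathcal L(s)\zeta(2s)$, the four gamma factors and the Dirichlet series is a constant multiple of the completed function $\Lambda(s,\pi_j\times\pi_k)$. This function is entire for $j\neq k$, and has simple poles at $0$ and $1$ for $j=k$ \cite{Ja}. All local root numbers are $1$, so $\Lambda(s)=\Lambda(1-s)$. Moving the contour to $\Re s=-2$ and reflecting gives $\frac1{2\pi i}\int_{(3)}(2s-1)\Lambda(s)\,ds=\operatorname{Res}_1\Lambda$, as required.
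\end{proof}

With $\tau=(t+t')/2$ and $u=(t-t')/2$, define
$$\mathcal R_s(\tau)=\frac{\Gamma(s+i\tau)\Gamma(s-i\tau)}{\Gamma(1+i\tau)\Gamma(1-i\tau)},\qquad h_s(t,t')=w(\tau)\mathcal R_s(\tau)\Gamma(s+iu)\Gamma(s-iu).$$
For $\Re s=3$, the function $\sum_{\pm,\pm}h_s(\pm t,\pm t')$ is even in each variable, and is holomorphic and rapidly decreasing for $|\Im t|,|\Im t'|\leq2$. It equals the product of gamma factors in Lemma \ref{detect} times a function independent of $s$. If we use it in place of that product, the right-hand side of the lemma becomes
$$1_{j=k}L_j\Big(w(t_j)+w(-t_j)+2w(0)\frac{\pi t_j}{\sinh\pi t_j}\Big).$$

Multiply by $\lambda_j(\fl)\phi_j(z)^2\phi_k(z)^2$ and sum over $j,k$. Adding the terms in which one form is locally constant makes a negligible change, since there either $w(\tau)$ is negligible or $|u|\gg T$. Write $d_g=d_g(z)$ for the distance from $z$ to $gz$. The pre-trace formula in both variables gives, up to a negligible error,
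\begin{equation}\label{pairs}
\sum_{t_j>0}w(t_j)L_j\lambda_j(\fl)\phi_j(z)^4=V^2\sum_\fn\sum_{g,g'\in G(F)}c_{\fl,\fn}(g)c_\fn(g')\,k_{\N\fn}(d_g,d_{g'}),
\end{equation}
where
$$k_N(d,d')=\frac1{2\pi i}\int_{(3)}\frac{\mathcal G(s)}{4\pi^4N^s}\iint_{\mathbb R^2}h_s(t,t')\frac{t\sin td}{\sinh d}\,\frac{t'\sin t'd'}{\sinh d'}\,dt\,dt'\,ds.$$
Fourier inversion of the beta integral gives
$$E_s(y):=\int_{\mathbb R}\Gamma(s+iu)\Gamma(s-iu)e^{iuy}du=2\pi\Gamma(2s)\big(2\cosh\tfrac y2\big)^{-2s}.$$
Since $td\mp t'd'=\tau(d\mp d')+u(d\pm d')$, we obtain
\begin{gather}
k_N(d,d')=\frac{A_N(d-d',d+d')-A_N(d+d',d-d')}{\sinh d\,\sinh d'},\label{kA}\\
A_N(x,y)=\frac1{2\pi i}\int_{(\sigma)}\frac{\mathcal G(s)}{4\pi^4N^s}\int_{\mathbb R}w(\tau)\mathcal R_s(\tau)\big(\tau^2E_s(y)+E_s''(y)\big)\cos(\tau x)\,d\tau\,ds\label{Adef}
\end{gather}
for any $\sigma>0$.

\begin{lem}\label{kernel}
For fixed $\sigma\geq\eta$, $A\geq0$ and integers $i,j\geq0$,
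\begin{align*}
\partial_x^i\partial_y^jA_N(x,y)&\ll T^iH(T^2/N)^\sigma e^{-(\sigma-\eta)|x|-\sigma|y|}(1+H|x|)^{-A},\\
k_N(d,d')&\ll\frac{H(T^2/N)^\sigma e^{-(\sigma-\eta)(d+d')}(1+H|d-d'|)^{-A}}{(\sinh d+1/T)(\sinh d'+1/T)}.
\end{align*}
\end{lem}
\begin{proof}
We have $E_s^{(j)}(y)\ll(1+|s|)^{O(1)}e^{-\pi|\Im s|-\sigma|y|}$. For $|\Im\tau|\leq\sigma-\eta$ and $|\tau-T|\leq T/2$, Stirling's formula gives $\mathcal R_s^{(i)}(\tau)\ll(1+|s|)^{O(1)}T^{2\sigma-2-i}$. In the rest of this strip $\mathcal R_s$ grows polynomially and $w$ is negligible. Split the cosine into exponentials, move $\tau$ to $\Im\tau=\pm(\sigma-\eta)$ and integrate by parts. This proves the first bound. The numerator in \eqref{kA} is odd in each of $d,d'$. So the second bound follows from the first, using the mean value theorem in any variable smaller than $1/T$.
\end{proof}

There are $O(\N\fn^2e^{2d})$ elements $g\in G(F)\cap\mathcal H(\fn)$ with $d_g\leq d$. Taking $\sigma$ and then $A$ large, we see that the terms of \eqref{pairs} are negligible in total outside the range
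\begin{equation}\label{range}
\N\fn\,e^{d_g+d_{g'}}\leq T^{2+\eta},\qquad|d_g-d_{g'}|\leq T^{2\eta-1}.
\end{equation}
Integrate the sum over $\fn,g,g'$ in \eqref{pairs} against $\psi_0(z)\,dz$ and write the result as $\mathcal I+\mathcal D+\mathcal{OD}$. Here $\mathcal I$ contains the terms $g=g'=1$, and $\mathcal D$ contains the other terms with $g'=g^{\pm1}$.

\subsection{Auxiliary Lemmas}
Call $x\in\fo$ \emph{admissible} if its real embeddings are $O(1)$ and $|x|\leq T^{O(1)}$. Call $\gamma\in\OO$ admissible if $\nr\gamma$ is admissible and its Frobenius norm satisfies $\|\gamma\|\leq T^{O(1)}$. As $B$ is definite at the real places, traces of admissible quaternions and of their products are admissible. For $D\neq0$ let $\ff_D^2$ be the largest square ideal dividing $D$.

\begin{lem}\label{adm}
\textup{(a)} Admissible numbers are $\gg1$-separated in $\C$.

\textup{(b)} A nonzero admissible number has $\pl1$ admissible divisors. It has $\pl1$ representations in admissible variables by a fixed nondegenerate binary quadratic form over $F$.

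\textup{(c)} The sum of $\N\ff_D$ over admissible $D$ with $0<|D|\leq Y$ is $\pl Y^2$.

\textup{(d)} For $R\geq1$ there are $\pl R^2$ admissible $v\in\OO$ with $\tr v=0$, $\|v\|\ll R$ and $v^2$ given.
\end{lem}
\begin{proof}
Part (a) holds because a nonzero integer has norm at least $1$. In a fixed number field, an ideal has $(\log T)^{O(1)}$ generators of size $T^{O(1)}$ at every infinite place. With the divisor bound in $F$ and in a fixed quadratic algebra over $F$, this gives (b). It also bounds the sum in (c) by $\pl\sum_{\N\ff\ll Y}\N\ff\cdot Y^2/\N\ff^2$. For (d), diagonalize the anisotropic form $v^2$, fix one coordinate in $O(R^2)$ ways and use (b).
\end{proof}

Because $\fl$ is a square, both $c_{\fl,\fn}$ and $c_\fn$ are supported in $\mathcal H(\fl\fn)$.

\begin{lem}\label{reps}
There is a fixed finite set $\mathcal E\subset F^\times$, whose only square is $1$, with the following property. Any $g,g'\in G(F)\cap\mathcal H(\fl\fn)$ satisfying \eqref{range} somewhere on $\Omega$ have admissible representatives $\gamma,\gamma'$ with
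$$\nr\gamma=n,\qquad\nr\gamma'=\epsilon n,\qquad\epsilon\in\mathcal E,$$
where $(n)(\fl\fn)^{-1}$ lies in a fixed finite set and $|n|^2\asymp\N(\fl\fn)$.
\end{lem}
\begin{proof}
Any representative $\gamma$ lies in $\mathfrak b\OO$ for a fractional ideal $\mathfrak b$ such that $(\nr\gamma)=\mathfrak b^2\mathfrak d\fl\fn$ with $\mathfrak d\mid\fD$. Scale $\gamma$ so that $\mathfrak b$ lies in a fixed set of integral representatives of the class group. Then scale by a unit so that $\nr\gamma\asymp1$ at the real places. Treat $\gamma'$ in the same way. The quotient of the norms has bounded denominator and is bounded at all infinite places, so it lies in a finite set. If it is a square, divide $\gamma'$ by its square root and multiply both quaternions by a fixed integer.
\end{proof}

Let $\gamma\in\mathrm{GL}_2(\C)$ have trace $a$, determinant $n$ and discriminant $D=a^2-4n$. We attach to it the following functions of $z\in\HH$:
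$$U=2|n|\cosh d_\gamma,\qquad p=\sqrt{U+2|n|},\qquad q=\sqrt{U-2|n|},\qquad m=\nabla U.$$
By \emph{working at $z$} we mean conjugating all matrices so that $z$ becomes the point fixed by $\mathrm{SU}(2)$. Then $U=\|\gamma\|^2$, and $p,q$ are the sum and difference of the singular values. Note that $pq=2|n|\sinh d_\gamma$ and $m=pq\nabla d_\gamma$.

For a pair as in Lemma \ref{reps}, let $U',p',q',m'$ be the functions attached to $\epsilon^{-1/2}\gamma'$. By \eqref{range} we may divide the pairs into dyadic ranges $\|\gamma\|\asymp\|\gamma'\|\asymp R$ with $1\leq R\pl T^{1/2}$. On $\Omega$ we then have $p\asymp p'\asymp R$, and Lemma \ref{kernel} with $\sigma=\eta$ gives
\begin{equation}\label{weight}
c_{\fl,\fn}(g)c_\fn(g')k_{\N\fn}(d_g,d_{g'})\pl\frac{T}{|n|^2(\sinh d_g+1/T)^2}\ll\frac T{R^2(q+1/T)^2}.
\end{equation}
Each pair $(\gamma,\gamma')$ arises from $O(1)$ triples $(\fn,g,g')$.

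Suppose $D\neq0$. Use cylindrical coordinates about the axis of $\gamma$, with radius $\rho$, angle $\theta$ and position $\ell$ along the axis. Diagonalizing $\gamma$, we find
\begin{equation}\label{cyl}
U=U_0+|D|\sinh^2\rho,\qquad U_0=\frac{|a|^2+|D|}2,\qquad dz=\frac{dU\,d\theta\,d\ell}{2|D|}.
\end{equation}
Writing $a=(n/|n|)^{1/2}(x+iy)$, we deduce
\begin{equation}\label{grad}
|m|^2=4(U-U_0)(U-U_0+|D|)=4(p^2q^2-q^2x^2-p^2y^2).
\end{equation}
On $\Omega$ the coordinate $\ell$ varies by $O(1)$, and $dU=2q\,dq$. Hence for admissible nonscalar $\gamma$,
\begin{equation}\label{oneorbit}
\int_\Omega\frac{dz}{(q+1/T)^2}\pl\frac1{|D|}.
\end{equation}
Here $D\neq0$ because $B$ is a division algebra.

\begin{lem}\label{traces}
\textup{(a)} Fix $D\neq0$ and $Q\geq1$. There are $O(R^2Q|D|^{-1/2})$ admissible $a$ for which $p\ll R$ and $q\leq Q$ at some point.

\textup{(b)} Fix $\epsilon,D,a,U$, and so $n,p,q,|m|$, with $p\asymp R$. Let $\mathcal T(D,a,U)$ be the set of admissible $a'$ that occur as the trace of a matrix of determinant $\epsilon n$ with $p'\asymp R$, $q'-q\pl1$ and $|m'|-|m|\pl R$ at some point. Then $\#\mathcal T(D,a,U)\pl R$.
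\end{lem}
\begin{proof}
(a) We have $|a|^2,|D|\ll R^2$ and $p^2q^2\geq U_0^2-4|n|^2=\big(\Re(\bar a\sqrt D)\big)^2$. So $a$ lies in a rectangle with sides $O(R)$ and $O(RQ|D|^{-1/2})$, and the second quantity is $\gg1$.

(b) Choose $1\leq L\pl1$ with $|q'-q|\leq L$ and $\big||m'|-|m|\big|\leq LR$. Let $x',y'$ be the coordinates of $\epsilon^{-1/2}a'$ used in \eqref{grad}, so that $|x'|\leq p'$ and $|y'|\leq q'$. This proves the claim if $q\leq2L$. Otherwise $p'/p$ and $q'/q$ are $1+O(L/q)$, and \eqref{grad} gives
$$\frac{x'^2}{p^2}+\frac{y'^2}{q^2}=1-\frac{|m|^2}{4p^2q^2}+O\Big(\frac Lq\Big).$$
This region has area $O(LR)$ and is bounded by at most two ellipses of length $O(R)$. Now use Lemma \ref{adm}(a).
\end{proof}

For a pair $\gamma,\gamma'$ with traces $a,a'$, put $v=2\gamma-a$ and $v'=2\gamma'-a'$, and
$$D=v^2,\qquad D'=v'^2,\qquad b=\tfrac12\tr(vv'),\qquad\Delta=b^2-DD'=-4\nr(\gamma\gamma'-\gamma'\gamma).$$
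These numbers are admissible, and $\Delta=0$ exactly when the pair commutes. The relation between the norms becomes
\begin{equation}\label{norms}
D'-\epsilon D=a'^2-\epsilon a^2.
\end{equation}
The next lemma is a number field version of the bound of Venkov and Pall behind Linnik's basic lemma. The argument on the tree follows \cite{ELMV}.

\begin{lem}\label{classes}
The noncommuting pairs in $\OO^2$ with given admissible $a,a',D,D',b$ form $\pl\N\ff_D$ classes under conjugation by $\Gamma$. They are all conjugate under $G(F)$.
\end{lem}
\begin{proof}
The elements $1,v,v',vv'$ form a basis of $B$ whose multiplication table depends only on $D,D',b$. So the Skolem--Noether theorem gives the second assertion. The number of classes is then at most the number of maximal orders containing one fixed pair, which is a product of local counts. The local count is $1$ at $\fp\mid\fD$.

At other $\fp$, the maximal orders are the vertices of a tree. Those containing $\gamma$ lie within distance $i$ of a vertex, an edge or a line, where $\fp^i$ is the conductor of $\fo_\fp[\gamma]$. In particular $\fp^i\mid\ff_D$. If two vertices at distance $l$ contain the pair, then $\gamma,\gamma'$ are simultaneously triangular modulo $\fp^l$, and so $\fp^l\mid\Delta$. The local count is thus $1$ for $\fp\nmid\Delta$, and always at most $3(1+\operatorname{ord}_\fp\Delta)\N\fp^i$. The divisor bound finishes the proof.
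\end{proof}

\subsection{Evaluating the Diagonal}
Put $\mathcal M=V^{-1}P\zeta(2)Z_\fl(1)\int\psi_0\,dz$.

\begin{lem}\label{identity}
We have $\mathcal I-\mathcal M\pl T^{5/2}$.
\end{lem}
\begin{proof}
We have $\sum_\fn c_{\fl,\fn}(1)c_\fn(1)\N\fn^{-s}=Z_\fl(1+2s)$. Hence $\mathcal I$ is $\int\psi_0\,dz$ times
$$\frac1{2\pi i}\int_{(3)}\frac{\mathcal G(s)Z_\fl(1+2s)}{2\pi^4}\int_{\mathbb R}w(\tau)\mathcal R_s(\tau)\big(\tau^4E_s(0)+2\tau^2E_s''(0)+E_s^{(4)}(0)\big)\,d\tau\,ds.$$
With negligible error, restrict to $|\tau-T|\leq T/2$ and $|\Im s|\leq T/4$. Now move to $\Re s=-1/4$, where the integral is $\pl T^{5/2}$. The functions $E_s''(0)$ and $E_s^{(4)}(0)$ are regular at $s=0$, while $E_s(0)$ has residue $\pi$. As $\mathcal R_0(\tau)=\tau^{-2}$, the only pole contributes $\mathcal G(0)Z_\fl(1)P/\pi$. Lemma \ref{detect} completes the proof.
\end{proof}

\begin{lem}\label{diagonal}
We have $\mathcal D-2\mathcal M\pl T^{3-1/20}$.
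\end{lem}
\begin{proof}
Put $d_0=T^{-1/20}$. If $d_g\leq2d_0$ then $q\ll Rd_0$. By \eqref{weight}, \eqref{oneorbit} and Lemmas \ref{adm}(d) and \ref{traces}(a), this region contributes, for each dyadic $R$,
$$\pl\frac T{R^2}\sum_{0<|D|\ll R^2}\frac{R^2}{|D|}\cdot\frac{R^2(1+Rd_0)}{|D|^{1/2}}\ll TR^3(1+Rd_0)\pl T^3d_0.$$
The involutions have $a=0$ and contribute $\pl TR^2$ in the same way. Both $c_\fn(g)$ and $d_g$ are invariant under inversion, so the terms $g'=g$ and $g'=g^{-1}$ are equal. For $d\geq d_0$ the term $A_N(2d,0)$ in \eqref{kA} is negligible.

Fix a smooth function $\kappa$ that vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. It remains to evaluate
\begin{equation}\label{diagsum}
\sum_\fn\sum_gc_{\fl,\fn}(g)c_\fn(g)\,\kappa(d_g/d_0)\frac{A_{\N\fn}(0,2d_g)}{\sinh^2d_g},
\end{equation}
where we may take $\N\fn\leq T^{2+\eta}$. We expand the inner sum spectrally. By Lemma \ref{kernel} and integration by parts, the Selberg transform of its kernel satisfies
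$$4\pi\int_0^\infty\kappa(y/d_0)A_N(0,2y)\frac{\sin ty}{t\sinh y}\,dy\pl T(1+d_0|t|)^{-10}$$
on the spectrum. The operator with kernel $c_{\fl,\fn}c_\fn$ is a combination of $\pl1$ operators $T_{\fn'}$ with $\fn'\mid\fn$, with coefficients $\pl\N\fn^{-1/2}$. By \eqref{known}, the forms that are not locally constant contribute
$$\pl Td_0^{-3}\sum_{\N\fn\leq T^{2+\eta}}\N\fn^{-3/8}\pl T^{12/5}.$$

On $\chi\circ\nr$ the operator has eigenvalue $\chi(\fn)\E[\lambda(\fl)\lambda(\fn)^2]\pl1$, and the spherical function is $1$. We remove $\kappa$ at a total cost $\pl T^3d_0$ and restore the full sum over $\fn$. Since $\int_{\mathbb R}E_s(y)\,dy=2\pi\Gamma(s)^2$, the contribution of $\chi$ is
$$\frac1{2\pi i}\int_{(3)}\frac{\mathcal G(s)\Gamma(s)^2}{2\pi^2V}\,L(s,\chi)\sum_\fa\frac{\chi(\fa)\E[\lambda(\fl)\lambda(\fa^2)]}{\N\fa^s}\int_{\mathbb R}w(\tau)\mathcal R_s(\tau)\tau^2d\tau\,ds.$$
On $\Re s=1/2$ this integral is $\pl T^2$. Only the trivial character gives a pole, at $s=1$, and the residue is $V^{-1}P\zeta(2)Z_\fl(1)$. Integrating \eqref{diagsum} against $2\psi_0$ proves the lemma.
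\end{proof}

\subsection{Bounding the Off-Diagonal}
Fix $\epsilon$ and a dyadic $R$. At least one of $\gamma,\gamma'$ is not a scalar. We use only upper bounds for the Hecke kernels, so we may assume that it is $\gamma$. Define
$$\mathcal S=\sum_{(\gamma,\gamma')}\int_\Omega\frac{1_{\mathcal C}(z)}{(q+1/T)^2}\,dz.$$
The sum is over admissible pairs with $\gamma\notin F$, $\nr\gamma'=\epsilon\nr\gamma$ and $\gamma'\neq\pm\gamma,\pm\bar\gamma$. The condition $\mathcal C$ is
\begin{equation}\label{cond}
p\asymp p'\asymp R,\qquad q-q'\pl1/R,\qquad|m-m'|\pl R.
\end{equation}

\begin{lem}[Stationary phase]\label{phase}
Up to a negligible error, the pairs belonging to $\epsilon,R$ contribute $\pl TR^{-2}\mathcal S$ to $\mathcal{OD}$.
\end{lem}
\begin{proof}
There are $T^{O(1)}$ pairs, so we may treat each separately. Put $d=d_g$, $d'=d_{g'}$ and $f=d-d'$. Take a smooth partition of unity by balls of radius $T^{-1/2}$, and consider a ball with centre $z_0$. As $f$ is $4$-Lipschitz, we may assume $|f(z_0)|\leq5T^{-1/2}$ by \eqref{range}.

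Suppose first that $|m-m'|\leq R^2T^{\eta-1/2}$ at $z_0$. The Hessians of $U,U'$ are $O(R^2)$, so $|m-m'|\pl R$ on the whole ball. Where \eqref{range} holds we also have $q-q'\ll R|f|\pl1/R$. Thus \eqref{weight} gives the stated bound for these balls.

In the other case, put $d_*=\min(1,d(z_0))$. We have $m=pq\nabla d$ and $m'=p'q'\nabla d'$, with $pq\asymp R^2d_*$ and $pq-p'q'\ll R^2T^{-1/2}$ at $z_0$. It follows that
$$d_*\gg T^{\eta-1/2},\qquad J:=T^{1/2}|\nabla f(z_0)|\gg T^\eta/d_*.$$
On the ball, the derivatives of $d,d'$ of order $i\geq1$ are $O(d_*^{1-i})$, and $A_N(d+d',f)$ is negligible. Insert \eqref{Adef} for $A_N(f,d+d')$, restrict to $\tau\asymp T$ and rescale the ball to unit size. The phase $\tau f$ then has gradient of size $J$, and its higher derivatives are $O(1/d_*)=O(JT^{-\eta})$. Each derivative of the amplitude costs $O(1+|s|)$. Repeated integration by parts in $z$ shows that the integral is negligible.
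\end{proof}

\begin{lem}\label{count}
We have $\mathcal S\pl R^{6-1/20}$.
\end{lem}
\begin{proof}
All sums below run over admissible numbers with $a,a'\ll R$ and $D,D',b\ll R^2$, and $D\neq0$.

\emph{Step 1: commuting pairs.} Here $v'=(b/D)v$ and $b^2=DD'$. If $D'=\epsilon D$, then $\epsilon$ is a square, so $\epsilon=1$, $v'=\pm v$ and $a'=\pm a$. These pairs are excluded. Hence $D,D'$ determine $\pl1$ pairs $(a,a')$, by \eqref{norms} and Lemma \ref{adm}(b).

Let $|D|\asymp Y$. There are $O(R^2Y)$ nonzero values of $b$, each with $\pl1$ choices of $D$. For $b=0$ there are $O(Y^2)$ choices of $D$. By \eqref{oneorbit} and Lemma \ref{adm}(d), the contribution is $\pl R^2Y\cdot R^2/Y=R^4$.

\emph{Step 2: unfolding the noncommuting pairs.} The integrand of $\mathcal S$ is equivariant under conjugation, and the $\Gamma$-translates of $\Omega$ have bounded overlap. So one conjugacy class contributes at most a constant times the integral over all of $\HH$ for a single representative.

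Fix $D,a,a'$, which determine $D'\neq0$. Conjugate in $\mathrm{PGL}_2(\C)$ so that
$$v=\begin{pmatrix}\sqrt D&0\\0&-\sqrt D\end{pmatrix},\qquad v'=\begin{pmatrix}b/\sqrt D&\alpha\\\beta&-b/\sqrt D\end{pmatrix},\qquad\alpha\beta=-\frac\Delta D.$$
On the quadric $\mathcal Q$ of traceless complex matrices with square $D'$, consider the measures
$$\nu=\frac1{|D|}\,d^2b\,\frac{d^2\alpha}{|\alpha|^2},\qquad\nu_0=\frac1{|D|}\sum_{\substack{b\text{ admissible}\\\Delta\neq0}}\delta_b\otimes\frac{d^2\alpha}{|\alpha|^2}.$$
The first is the Leray measure of $\mathcal Q$, so it is invariant under conjugation.

Let $z_U$ be the point with coordinates $(U,0,0)$ in \eqref{cyl}. Let $\mathcal Y$ be the set of $v'\in\mathcal Q$ for which \eqref{cond} holds at $z_U$. Varying $(\theta,\ell)$ amounts to conjugating by diagonal matrices, which multiplies $\alpha$ by $e^{\ell+i\theta}$. By \eqref{cyl} and Lemma \ref{classes}, the noncommuting pairs contribute
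\begin{equation}\label{unfold}
\pl\sum_{D,a}\N\ff_D\int_{U\geq U_0,\ U\asymp R^2}\ \sum_{a'\in\mathcal T(D,a,U)}\nu_0(\mathcal Y)\,\frac{dU}{(q+1/T)^2}.
\end{equation}
We split $\mathcal Y$ according to the size of $\|vv'-v'v\|\ll R^2$, working at $z_U$. Put $W_0=R^{21/20}$.

\emph{Step 3: large commutators.} Let $\mathcal Y_W$ be the part where this norm is $\asymp W$, with $W\geq W_0$ dyadic. We claim that
\begin{equation}\label{flow}
\nu_0(\mathcal Y_W)\pl\frac{R(1+q)}W\cdot\frac{R^2}{R^2+|m|^2}.
\end{equation}
Work at $z_U$. After dividing $\mathcal Y_W$ into three parts, we may assume that $|\tr(\xi(vv'-v'v))|\asymp W$ for one member $\xi$ of a fixed basis of $\mathfrak{sl}_2(\C)$. Consider the flow $v'\mapsto e^{\omega\xi}v'e^{-\omega\xi}$ with $\omega\in\C$. Along it, $|\partial_\omega b|\asymp W$ at $\omega=0$, and $\partial_\omega^2b\ll R^2\leq W^2$ for $|\omega|\leq1$. Hence, for a small constant $c$ and $|\omega|\leq2c/W$, the flow changes $b$ by an amount $\asymp W|\omega|$. By Lemma \ref{adm}(a) it cannot reach an admissible value of $b$ in this range unless $\omega=0$.

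The flow is therefore injective on $\{|\omega|\leq c/W\}\times(\mathcal Y_W\cap\operatorname{supp}\nu_0)$. Call the image $\mathcal Y^+$. The pullback of $\nu$ is invariant under translation in $\omega$. Evaluating it at $\omega=0$ shows that it is $\asymp W^2\,d^2\omega\otimes\nu_0$. Thus $\nu_0(\mathcal Y_W)\ll\nu(\mathcal Y^+)$.

The flow moves $\gamma'$ by $O(R/W)$. So on $\mathcal Y^+$ we have $q'-q\pl R/W$ and $|m'-m|\pl R$. In particular $U'=q'^2+2|n|$ lies in an interval of length $\pl R(1+q)/W$. Now $\mathcal Q$ is the quotient of $\mathrm{PGL}_2(\C)$ by a torus, so \eqref{cyl} shows that the image of $\nu$ under $U'$ is a multiple of Lebesgue measure on a half-line. The multiple does not depend on $D'$, because scaling $v'$ by $\lambda$ multiplies both measures by $|\lambda|^2$. For given $U'$, the direction of $m'$ is uniformly distributed by $\mathrm{SU}(2)$-invariance. The proportion of directions with $|m'-m|\pl R$ is $\pl R^2/(R^2+|m|^2)$. This proves \eqref{flow}.

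By Lemma \ref{traces}(b), this part of \eqref{unfold} is
$$\pl\frac{R^2}W\sum_{D,a}\N\ff_D\int\frac{1+q}{(q+1/T)^2}\,\frac{R^2}{R^2+|m|^2}\,dU.$$
The integral over $q\leq1$ is $\pl1$. By \eqref{grad} we have $|m|^2\geq4|D|(U-U_0)$, so the integral over $q\asymp Q\geq1$ is $\pl R^2/(Q|D|)$. Lemmas \ref{traces}(a) and \ref{adm}(c) now give the bound
$$\frac{R^2}W\sum_D\N\ff_D\Big(\frac{R^2}{|D|^{1/2}}+\frac{R^4}{|D|^{3/2}}\Big)\pl\frac{R^7}W\leq R^{6-1/20}.$$

\emph{Step 4: small commutators.} On the remaining part $\mathcal Y_0$ we have $b^2-DD'\ll W_0^2$. The number of admissible $b$ with this property is
$$\ll1+\min\big(W_0^2,\,W_0^4/|DD'|\big)\leq1+W_0^{26/7}|DD'|^{-6/7}.$$
By \eqref{cyl} the point $z_U$ is within $O(\log T)$ of the base point, so $|\alpha|,|\beta|\leq T^{O(1)}$. Also $|\alpha\beta|\gg R^{-2}$ since $\Delta\neq0$. The integral over $\alpha$ is therefore $O(\log T)$, and
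$$\nu_0(\mathcal Y_0)\pl|D|^{-1}+W_0^{26/7}|D|^{-13/7}|D'|^{-6/7}.$$

In \eqref{unfold}, bound the integral over $U$ by $O(\log T)$ times the largest value of the sum over $a'$. For each $D$ this leaves $\pl R^3$ pairs $(a,a')$, by Lemma \ref{traces}(b). The term $|D|^{-1}$ thus contributes $\pl R^5$. By \eqref{norms}, each value $D'\neq\epsilon D$ comes from $\pl1$ of these pairs, and $D'=\epsilon D$ comes from $O(R^2)$ of them. As the values $D'$ are separated and nonzero,
$$\sum_{(a,a')}|D'|^{-6/7}\pl R^{12/7}+R^2|D|^{-6/7}.$$
By Lemma \ref{adm}(c), the second term contributes
$$\pl W_0^{26/7}\sum_D\N\ff_D\Big(\frac{R^{12/7}}{|D|^{13/7}}+\frac{R^2}{|D|^{19/7}}\Big)\pl W_0^{26/7}R^2=R^{6-1/10}.\qedhere$$
\end{proof}

Lemmas \ref{phase} and \ref{count} give $\mathcal{OD}\pl T\max_RR^{4-1/20}\pl T^{3-1/40}$. Together with \eqref{pairs} and Lemmas \ref{identity} and \ref{diagonal}, this proves Proposition \ref{twisted}.

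\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{main}]
As in \cite{Kh}, we remove the weight $L_j$ by a zero density estimate. The terms with $t_j>2T$ are negligible.

We first show that only $O(T)$ of the $\pi_j$ with $t_j\leq2T$ are dihedral. Such a $\pi_j$ is induced from a character of bounded conductor of one of finitely many quadratic extensions of $F$. The components of this character over the real places lie in a finite set. Over the complex place they are $|\cdot|^{it_j}$ and $|\cdot|^{-it_j}$. By Dirichlet's theorem there is a unit of relative norm $1$ whose absolute values at these two places differ from $1$. The character is trivial on this unit, which confines $t_j$ to finitely many arithmetic progressions. Each value of $t_j$ belongs to $O(1)$ characters.

For the other forms, $\ad\pi_j$ is cuspidal on $\mathrm{GL}_3$ \cite{GJ} and has analytic conductor $O(T^4)$. It determines $\pi_j$ up to a twist \cite{Ra}, and so up to $O(1)$ choices. Thorner and Zaman \cite[Theorem 1.2]{TZ} showed that the cuspidal $L$-functions on $\mathrm{GL}_3$ over $F$ of conductor at most $Q$ have in total $O((QT)^{c_F(1-\sigma)})$ zeros with $\Re s>\sigma$ and $|\Im s|\leq T$. So there is a small $\vartheta=\vartheta(F)>0$ such that, with $O(T)$ exceptions including the dihedral forms,
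$$L(s,\ad\pi_j)\neq0\qquad\text{for }\Re s>1-3\vartheta,\ |\Im s|\leq T.$$
For a nonexceptional form, the Borel--Carath\'eodory and three circles theorems give $L(s,\ad\pi_j)^{\pm1}\ll_\varepsilon T^\varepsilon$ for $\Re s\geq1-\vartheta$ and $|\Im s|\leq T/2$.

Write $1/L(s,\ad\pi_j)=\sum_\fa\mu_j(\fa)\N\fa^{-s}$. Its Euler factor is $1-\lambda_j(\fp^2)x+\lambda_j(\fp^2)x^2-x^3$ with $x=\N\fp^{-s}$. Thus $\mu_j(\fa)$ is $0$ or $\pm\lambda_j(\fl)$, for a square $\fl\mid\fa^2$ and a sign depending only on $\fa$. Put $Y=T^{\eta/3}$ and
$$M_j=\sum_\fa\frac{\mu_j(\fa)}{\N\fa}e^{-\N\fa/Y}=\frac1{2\pi i}\int_{(1)}\frac{\Gamma(s)Y^s}{L(1+s,\ad\pi_j)}\,ds.$$
The terms with $\N\fa>T^{\eta/2}$ are negligible, and $M_j\pl1$. For nonexceptional $j$, a shift to $\Re s=-\vartheta$ gives $L_jM_j=1+O(T^{-\vartheta\eta/4})$. For every $j$, the convexity principle and the exponent $7/64$ give $L_j\ll T^{1/2}$. By \eqref{known},
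$$\sum_{j\text{ exceptional}}(1+|L_jM_j|)\|\phi_j\|_4^4\pl T^{5/2}.$$

Now apply Proposition \ref{twisted} to each term of $M_j$. The main terms add up to $3VP\int\psi\,d\mu$ times
$$\frac1{2\pi i}\int_{(1)}\Gamma(s)Y^s\prod_{\fp\nmid\fD}\E\Big[\frac{L_\fp(1,\ad)}{L_\fp(1+s,\ad)}\Big]\,ds.$$
Since $\E[\lambda(\fp^2)]=1/\N\fp$, each factor is $1+O(\N\fp^{-3/2})$ for $\Re s\geq-1/4$. Each equals $1$ at $s=0$, so the integral is $1+O(Y^{-1/4})$.

Choose $\eta$ small in terms of $F$, and recall that $P\asymp T^{3-\eta}$. Taking $\psi=1$ and using positivity, we first obtain $\sum_jw(t_j)\|\phi_j\|_4^4\ll P$. This allows us to replace $L_jM_j$ by $1$ for general $\psi$. So for some $\delta_1=\delta_1(F)>0$,
$$\sum_{t_j>0}w(t_j)\int_X\psi\phi_j^4\,d\mu=3VP\int_X\psi\,d\mu+O(PT^{-\delta_1}).$$

Finally, keep $H$ fixed, integrate the centre of $w$ over $[T,2T]$ and divide by $\sqrt\pi H$. The resulting weight differs negligibly from the indicator function of $[T,2T]$, except within $H\log T$ of the endpoints. Those ranges contribute $O(T^2H\log T)$ by the case $\psi=1$. Hence
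$$\sum_{T<t_j\leq2T}\int_X\psi\phi_j^4\,d\mu=\frac{3V}{2\pi^2}\int_T^{2T}\tau^2d\tau\int_X\psi\,d\mu+O(T^{3-\delta})$$
with $\delta=\min(\delta_1,\eta/2)$. Summing over dyadic intervals proves the theorem.
\end{proof}

\end{document}
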